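\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Note}[Theorem]{Note}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{Borel Summation of Weil--Petersson Volumes\\ and Zograf's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mirzakhani and Zograf determined the large genus asymptotics of the Weil--Petersson volumes $V_{g,n}$ for $n=o(\sqrt g)$ up to a constant factor, which Zograf conjectured to be $1/\sqrt\pi$. We prove this conjecture. More generally, we give an explicit asymptotic formula for $V_{g,n}$ as $g\to\infty$ that is uniform over all $n\ge0$. We also show that the genus expansion of the volumes is Borel summable in every non-real direction, and we find the position and the leading coefficient of its first Borel singularities.
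\end{abstract}

\noindent\emph{Key words:} Weil--Petersson volumes; Zograf's conjecture; Borel summation; Stokes constant; first Painlev\'e hierarchy

\smallskip
\noindent\emph{Mathematics Subject Classification:} 14H10; 32G15; 34M40; 40G10

\section{Introduction}\label{intro}

The Weil--Petersson volume of the moduli space of hyperbolic surfaces of genus $g$ with $n$ cusps is
\[
V_{g,n}=\int_{\Mbar_{g,n}}\exp\big(2\pi^2\kappa_1\big).
\]
These numbers normalize the standard model of a random hyperbolic surface \cite{Mir}, and they appear in the genus expansion of Jackiw--Teitelboim gravity \cite{SSS}. In both subjects one needs their behavior for large genus.

The bounds of Grushevsky \cite{Gr} and of Schumacher and Trapani \cite{ST} show that $V_{g,n}$ grows like $(2g)!$ for fixed $n$, up to exponential factors. On the basis of numerical computations, Zograf \cite{Zo} conjectured that for fixed $n$
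\begin{equation}\label{zograf}
V_{g,n}=\frac{C_{\rm MZ}}{\sqrt g}\,(2g-3+n)!\,\big(4\pi^2\big)^{2g-3+n}\Big(1+\frac{c_n}{g}+O\big(g^{-2}\big)\Big),
\qquad C_{\rm MZ}=\frac1{\sqrt\pi}.
\end{equation}
Mirzakhani \cite{Mir} found the asymptotics of the ratios of neighboring volumes. Mirzakhani and Zograf \cite{MZ} then proved \eqref{zograf}, to all orders in $1/g$, with an undetermined constant $C_{\rm MZ}\in(0,\infty)$. They also showed that the leading term is valid for $n=o(\sqrt g)$. The opposite regime, $g$ fixed and $n\to\infty$, was settled by Manin and Zograf \cite{MaZ}. For surfaces with geodesic boundary in these two regimes see \cite{AM} and \cite{HT}.

The value $1/\sqrt\pi$ is supported by non-rigorous instanton calculations \cite{SSS,EGGLS}. Constants of this kind have been computed rigorously in two related problems. Kapaev \cite{Kap} treated the formal solution of the first Painlev\'e equation ${\rm P_I}$ by the Riemann--Hilbert method. Aggarwal \cite{Ag} treated intersection numbers of $\psi$-classes, and for a fixed number of insertions another proof, by Borel transforms of determinantal formulas, was given in \cite{EGGGL}. Factorial upper bounds for general genus expansions are in \cite{BEG}. We know of no earlier proof that $C_{\rm MZ}=1/\sqrt\pi$, and of no proved asymptotic formula for $V_{g,n}$ when $g\to\infty$ and $n$ is comparable to $g$ or larger.

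In this paper we obtain both. Theorem~\ref{uniform} gives $V_{g,n}$ with relative error $O(g^{-1/2})$, uniformly in $n\ge0$. Zograf's conjecture is Corollary~\ref{zografcor}, and Borel summability is Theorem~\ref{WPborel}.

Our Borel summability statement is modeled on Xia's study \cite{Xia} of the tronqu\'ee solutions of ${\rm P_{III}}$ and ${\rm P_{IV}}$, which rests on the theory of O.~Costin and R.~D.~Costin \cite{Co,CC}. There a change of variables brings each equation to one normal form. The normal form is analyzed in the Borel plane, where nonlinear terms become convolutions, and the results are then carried back to the original equation.

We recall the notation. For a formal series $\tilde f=\sum_{n\ge1}f_n\hbar^n$ and a function $H$ put
\[
\mathcal B\tilde f(p)=\sum_{n\ge1}\frac{f_n\,p^{n-1}}{(n-1)!},\qquad
\mathcal L_\phi H(\hbar)=\int_0^{\infty\ee^{\ii\phi}}H(p)\,\ee^{-p/\hbar}\,\dd p .
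\]
Then $\mathcal B(\tilde f_1\tilde f_2)=\mathcal B\tilde f_1*\mathcal B\tilde f_2$, where $(H_1*H_2)(p)=\int_0^pH_1(q)H_2(p-q)\,\dd q$. A simple example shows what we shall use. For $\tilde f=\sum(n-1)!\,\hbar^n$ we have
\[
\mathcal B\tilde f=\frac1{1-p},\qquad \mathcal B\big(\tilde f^2\big)=-\frac{2\log(1-p)}{2-p},\qquad
\mathcal B\log\big(1-\tilde f\big)=-\sum_{m\ge1}\frac1m\big(\mathcal B\tilde f\big)^{*m}.
\]
The last series converges on all of $\CC\setminus[1,\infty)$, because an $m$-fold convolution gains a factor $1/(m-1)!$. Convolution also weakens singularities, so the leading singularity at $p=1$ comes from the term $m=1$ and is explicit.

The generating series of the volumes is governed by a string equation, which is an infinite order member of the ${\rm P_I}$ hierarchy (see \cite{OS}). The theorems for finite systems used in \cite{Xia} therefore do not apply, and we normalize the spectral variable $z$ instead. The series is determined by an odd function $\theta(z)$, and the change of variable
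\begin{equation}\label{cov}
\theta(z)=w^3/3
\end{equation}
brings it to the normal form $\log\det(1-GA(\hbar))$. Here $A(\hbar)$ is a universal divergent matrix series built from the Airy function. The matrix $G$ records the change of variable and does not depend on $\hbar$. In the Borel plane this normal form behaves like the example above.

\section{Genus expansion of an odd function}\label{general}

\subsection{The formal series and its normal form}

Let
\[
F_g(t_0,t_1,\dots)=\sum_{n}\frac1{n!}\sum_{k_1,\dots,k_n\ge0}t_{k_1}\cdots t_{k_n}\int_{\Mbar_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n},
\]
where $2g-2+n>0$. For dimension reasons $F_g(0,0,t_2,t_3,\dots)$ vanishes if $g\le1$. If $g\ge2$, it is a homogeneous polynomial of degree $3g-3$ with $\deg t_k=k-1$, and the dilaton equation gives
\begin{equation}\label{dilaton}
F_g(0,t_1,t_2,\dots)=(1-t_1)^{2-2g}F_g\Big(0,0,\frac{t_2}{1-t_1},\frac{t_3}{1-t_1},\dots\Big).
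\end{equation}
We call an odd power series
\[
\theta(z)=\frac{z^3}{3}-\sum_{k\ge1}t_k\frac{z^{2k+1}}{(2k+1)!!},\qquad t_1\ne1,
\]
a \emph{phase}. We denote the right side of \eqref{dilaton} by $F_g[\theta]$ and put $\tilde F[\theta]=\sum_{g\ge2}F_g[\theta]\,\hbar^{2g-2}$. By homogeneity,
\begin{equation}\label{scaling}
F_g[c_1\theta(c_2z)]=c_1^{2-2g}F_g[\theta],\qquad c_1c_2\neq0 .
\end{equation}

Let $z=\zeta(w)$ be a power series solution of \eqref{cov}. It is odd. Define the matrix $G=(G_{ji})_{j,i\ge0}$ by
\begin{equation}\label{Gdef}
G(v,w)=\frac{\sqrt{\zeta'(v)}\sqrt{\zeta'(w)}}{\zeta(v)-\zeta(w)}-\frac1{v-w}=\sum_{j,i\ge0}G_{ji}\,v^jw^i .
\end{equation}
The asymptotic series of the Airy function and of its derivative are, in our scaling,
\[
a(z)=\sum_{k\ge0}\frac{\alpha_k\hbar^k}{z^{3k}},\quad b(z)=\sum_{k\ge0}\frac{\beta_k\hbar^k}{z^{3k}},\qquad
\alpha_k=\Big(\frac32\Big)^k\frac{(\frac16)_k(\frac56)_k}{k!},\quad \beta_k=\frac{1+6k}{1-6k}\,\alpha_k .
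\]
For $n\ge1$ let $A_n$ be the matrix supported on the antidiagonal $i+j=3n-1$, with entries
\begin{equation}\label{Adef}
(A_n)_{ij}=\sum_{0\le k\le j/3}\big[(-1)^k\sigma^+_{n,k}+(-1)^j\sigma^-_{n,k}\big],\qquad
\sigma^\pm_{n,k}=\frac{\beta_k\alpha_{n-k}\pm\alpha_k\beta_{n-k}}2,
\end{equation}
and let $A(\hbar)=\sum_{n\ge1}\hbar^nA_n$.

\begin{Proposition}[normal form]\label{NF}
For every phase $\theta$ we have the identity of formal series in $\hbar$
\begin{equation}\label{NFeq}
\tilde F[\theta]=\log\det\big(1-GA(\hbar)\big)=-\sum_{m\ge1}\frac1m\tr\big(GA(\hbar)\big)^m .
\end{equation}
\end{Proposition}

\begin{Note}
The algebraic ingredients of Proposition~\ref{NF} are known. The entries of $A$ are the affine coordinates of the Witten--Kontsevich tau function, found by Zhou \cite{Zh} and rederived by Balogh and Yang \cite{BY}. Changes of the spectral variable act on tau functions in the work of Kazarian \cite{Kaz} and Alexandrov \cite{Al}, and the latter combines them with shifts of the times through the Virasoro constraints. As a check on signs, \eqref{NFeq} gives the known values $\int_{\Mbar_{2,1}}\psi_1^4=1/1152$ and $\int_{\Mbar_{2,2}}\psi_1^2\psi_2^3=29/5760$.
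\end{Note}

\subsection{Large order behavior and Borel sums}

We use \eqref{scaling} to move the relevant critical point to $z=1$. An entire phase $\Theta$ is called \emph{admissible} if
\begin{enumerate}[(a)]\itemsep=0pt
\item $\Theta(z)/z^3\ne0$ for $|z|\le1$;
\item $\Theta(1)=\frac12$, $\Theta'(1)=0$, and $\mu:=-2\Theta''(1)$ has positive real part;
\item $|\Theta(z)|>\frac12$ for $|z|=1$, $z\neq\pm1$.
\end{enumerate}
Entire functions carry the topology of locally uniform convergence. Throughout the paper
\[
N=2g-2 .
\]

\begin{Theorem}\label{large}
Uniformly for $\Theta$ in a compact set of admissible phases,
\[
F_g[\Theta]=\frac{(N-1)!}{(2\pi)^{3/2}\sqrt{\mu N}}\Big(1+O\big(N^{-1/2}\big)\Big),\qquad g\to\infty .
\]
\end{Theorem}

\begin{Theorem}\label{borel}
Let $\Theta$ be admissible, and assume that its critical values and finite asymptotic values are all real. Let $H=\mathcal B\tilde F[\Theta]$. Then
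\begin{enumerate}[$(i)$]\itemsep=0pt
\item $H$ extends analytically to $\mathcal O=\CC\setminus\big((-\infty,-1]\cup[1,\infty)\big)$, and it has at most exponential growth in every closed sector that meets the real axis only at $0$.
\item $H$ is odd, and $H(p)\sim\big(4\pi\sqrt{2\mu}\big)^{-1}(1-p)^{-1/2}$ as $p\uparrow1$.
\item For each sign, the functions $\mathcal L_\phi H$ with $\pm\phi\in(0,\pi)$ are continuations of one function $F^\pm$. For every $\delta>0$ and small $|\hbar|$, this function is analytic and asymptotic to $\tilde F[\Theta]$ in the sector $\pm\arg\hbar\in\big[-\frac\pi2+\delta,\frac{3\pi}2-\delta\big]$.
\end{enumerate}
\end{Theorem}

The functions $F^\pm$ play the role of the two tritronqu\'ee solutions in \cite{Xia}.

\section{Normalization and asymptotics of Weil--Petersson volumes}\label{WP}

\subsection{Borel sums of the genus expansion}

For $g\ge2$ put
\[
f_g(x)=\sum_{n\ge0}\frac{V_{g,n}}{(4\pi^2)^{3g-3+n}}\frac{x^n}{n!}=\sum_{n\ge0}\frac{x^n}{n!}\int_{\Mbar_{g,n}}\ee^{\kappa_1/2}.
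\]
Let $J_0$, $J_1$ be the Bessel functions and $j_0=2.404\ldots$ the first positive zero of $J_0$. The entire function
\[
X(u)=\sqrt{2u}\,J_1\big(\sqrt{2u}\big),\qquad X'(u)=J_0\big(\sqrt{2u}\big),
\]
maps $[0,u_c]$ increasingly onto $[0,x_c]$, where $u_c=j_0^2/2$ and $x_c=j_0J_1(j_0)$. We denote its inverse by $u(x)$ and regard functions of $u$ also as functions of $x$. Define
\begin{equation}\label{theta}
\theta_u(z)=\int_0^zs^2J_0\big(\sqrt{2u+z^2-s^2}\big)\,\dd s=\sum_{k\ge1}X^{(k)}(u)\frac{z^{2k+1}}{(2k+1)!!}.
\end{equation}
The second equality follows from Taylor's formula for $X'$ and the beta integral. For $0\le u<u_c$ let $z_1$ be the smallest positive zero of $\theta_u'$, and put
\begin{equation}\label{data}
S=2\theta_u(z_1),\qquad \mu=-\frac{z_1^2\,\theta_u''(z_1)}{\theta_u(z_1)},\qquad \Theta_u(z)=\frac{\theta_u(z_1z)}{S}.
\end{equation}
At $x=u=0$ we have $\theta_0(z)=\sin z-z\cos z$, so $z_1=\pi$, $S=2\pi$ and $\mu=\pi^2$.

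\begin{Proposition}\label{norm}\quad
\begin{enumerate}[$(i)$]\itemsep=0pt
\item The Taylor series of $u(x)$ and $f_g(x)$ converge for $|x|<x_c$, and $f_g(x)=F_g[\theta_{u(x)}]$.
\item For $0\le u<u_c$ the zero $z_1$ exists, $S$ and $\mu$ are positive, and $\Theta_u$ is admissible. The critical values of $\Theta_u$ are real, and it has no finite asymptotic value.
\item The family $\Theta_u$ extends analytically in $u$ to a compact convex neighborhood $\mathcal U\subset\CC$ of $[0,u_c]$, on which it remains admissible. The function $S/(u_c-u)^{5/2}$ extends analytically and without zeros to $\mathcal U$.
\end{enumerate}
\end{Proposition}

Section~\ref{general} now yields the following.

\begin{Theorem}\label{WPborel}
Let $0\le x<x_c$. The Borel transform of $\sum_{g\ge2}f_g(x)\hbar^{2g-2}$ is analytic in $\CC\setminus\big((-\infty,-S]\cup[S,\infty)\big)$ and is asymptotic to
\[
\frac{1}{4\pi\sqrt{2\mu S}}\,(S-p)^{-1/2}\qquad\text{as } p\uparrow S .
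\]
The series is Borel summable in every non-real direction, and its two sums are analytic in the sectors of Theorem~$\ref{borel}(iii)$.
\end{Theorem}

\subsection{Asymptotics for an arbitrary number of cusps}

For $0\le x<x_c$ put
\[
r(x)=\frac{2xz_1}{S},\qquad \nu(x)=\frac{x\,r'(x)}{r(x)},\qquad \nu(0)=1 .
\]

\begin{Theorem}\label{uniform}
The function $r$ has positive derivative and maps $[0,x_c)$ onto $[0,\infty)$. Given $g\ge2$ and $n\ge0$, evaluate $z_1$, $S$, $\mu$ and $\nu$ at the solution $x$ of $r(x)=n/(2g-2)$. Then, as $g\to\infty$,
\begin{equation}\label{main}
V_{g,n}=\frac{(4\pi^2)^{3g-3+n}\,(2z_1)^n}{2\pi(2g-2)\sqrt{\mu\nu}}\left(\frac{2g-2}{\ee S}\right)^{2g-2+n}\Big(1+O\big(g^{-1/2}\big)\Big),
\end{equation}
where the implied constant does not depend on $n$.
\end{Theorem}

\begin{Corollary}\label{zografcor}
Uniformly for $0\le n\le g^{2/3}$,
\[
V_{g,n}=\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt{\pi g}}\exp\Big(-\frac{n^2}{2\pi^2g}\Big)\Big(1+O\Big(\frac1{\sqrt g}+\frac{n^3}{g^2}\Big)\Big).
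\]
In particular the constant in the theorem of Mirzakhani and Zograf is $1/\sqrt\pi$, and \eqref{zograf} holds.
\end{Corollary}

\begin{Note}\quad
\begin{enumerate}[(i)]\itemsep=0pt
\item Theorem~\ref{uniform} and the fixed genus result of \cite{MaZ} together give the asymptotics of $V_{g,n}$ along every sequence with $g+n\to\infty$.
\item As $n/g\to\infty$, the phase tends to $\Theta_{u_c}=(5z^3-3z^5)/4$, which corresponds to ${\rm P_I}$. For that phase Theorem~\ref{large} amounts to the known value of the Stokes constant of the tritronqu\'ee solution \cite{Kap}. We do not use that value.
\item We do not study the continuation of the Borel transform across the two cuts.
\end{enumerate}
\end{Note}

\section{Proofs and further results}

Below, $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Proof of Proposition~\ref{NF}}

We first set $\hbar=1$ in $a$ and $b$. Split $\CC((z^{-1}))$ into $\mathcal H_+=\CC[z]$ and $\mathcal H_-=z^{-1}\CC[[z^{-1}]]$, and let $P_+$ be the projection onto $\mathcal H_+$. The space
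\[
W=\CC[z^2]\,a\oplus\CC[z^2]\,zb
\]
has a unique basis $e_j\in z^j+\mathcal H_-$, $j\ge0$. Define $A\colon\mathcal H_+\to\mathcal H_-$ by $Az^j=e_j-z^j=\sum_iA_{ij}z^{-i-1}$.

Let $K=z+z^{-1}\partial_z-\frac12z^{-2}$ be the operator of Kac and Schwarz \cite{KS}. From $24k\alpha_k=(6k-5)(6k-1)\alpha_{k-1}$ we get $Ka=zb$ and $K(zb)=z^2a$. Since $[K,z^2]=2$, the space $W$ is invariant under $K$ and $z^2$. The two differential equations also show that $a(z)b(-z)+a(-z)b(z)$ is constant, hence equal to $2$.

It follows that the numerator in
\begin{equation}\label{Akernel}
\frac{v\,[b(-v)a(w)-1]+w\,[a(-v)b(w)-1]}{v^2-w^2}=:\sum_{n\ge1}\hbar^nA_n(v,w)
\end{equation}
vanishes at $w=\pm v$, in each order of $\hbar$. The numerator has degree at most $1$ in each variable. So $A_n(v,w)$ is a homogeneous Laurent polynomial of degree $-3n-1$ containing only negative powers of $v$ and $w$. Expanding $(v^2-w^2)^{-1}$ in powers of $w/v$ gives
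\[
A_n(v,w)=\sum_{i,j}(A_n)_{ij}\,v^{-j-1}w^{-i-1}
\]
with the coefficients \eqref{Adef}. Now add $1/(v-w)$ to \eqref{Akernel}, set $\hbar=1$, and take the coefficient of $v^{-j-1}$. On the left we get an element of $W$ in the variable $w$, and on the right an element of $w^j+\mathcal H_-$. This element is $e_j$, so $A=\sum_nA_n$.

Let $\mathfrak n$ be the algebra spanned by the operators $z^k\partial_z^l$ with $k>l\ge0$, and let $\epsilon$ be a formal variable. An element $U$ of the group $1+\epsilon\mathfrak n[[\epsilon]]$ preserves $\mathcal H_+[[\epsilon]]$. Its block $U_{+-}$ from $\mathcal H_-$ to $\mathcal H_+$ has finite rank in each order of $\epsilon$. As in \cite{SW}, put
\[
\tau(U)=\det\big(1+U_{++}^{-1}U_{+-}A\big)=\det\big(U_{++}^{-1}P_+U(1+A)\big),
\]
where $\det=\exp\tr\log$. We use the Witten--Kontsevich theorem \cite{Ko} in its Grassmannian form \cite{KS,IZ,BY}: for formal times $t_k$,
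\begin{equation}\label{WK}
\log\tau\Big(\exp\sum_{k\ge0}t_k\frac{z^{2k+1}}{(2k+1)!!}\Big)=\sum_{g\ge0}F_g(t_0,t_1,\dots).
\end{equation}
Here we may take any $t_k\in\epsilon\CC[[\epsilon]]$ that tend to $0$ in the $\epsilon$-adic topology. Signs and scalings differ among the references. Ours are fixed by the first terms of the left side, which are $(\alpha_1-\beta_1)t_0^3/3+(2\alpha_1+\beta_1)t_1/3=t_0^3/6+t_1/24$.

Suppose that $h$ lies in the group and preserves $W[[\epsilon]]$. Then $h(1+A)=(1+A)h_W$ with $h_W=P_+h(1+A)$. Therefore
\begin{equation}\label{mult}
\tau(Uh)=\det\big(h_{++}^{-1}\,[U_{++}^{-1}P_+U(1+A)]\,h_{++}\big)\det\big(h_{++}^{-1}h_W\big)=\tau(U)\tau(h).
\end{equation}
Thus $\tau$ is a character of the stabilizer of $W[[\epsilon]]$. If $Y\in\epsilon\mathfrak n[[\epsilon]]$ preserves $W[[\epsilon]]$, then $\tau(\ee^Y)=\ee^{\chi(Y)}$ with $\chi(Y)=\tr(Y_{+-}A)$, and $\chi$ vanishes on commutators of such operators.

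The operators
\[
Y_k=z^{2k+2}K+(k+1)z^{2k}=z^{2k+1}\partial_z+\big(k+\tfrac12\big)z^{2k}+z^{2k+3},\qquad k\ge1,
\]
belong to $\mathfrak n$ and preserve $W$. Since $A$ changes degrees by multiples of $3$, we have $\chi(Y_1)=\chi(Y_2)=0$. For $k\ge3$ we have $[Y_1,Y_{k-1}]=2(k-2)Y_k$. Hence $\chi(Y_k)=0$ for all $k\geq 1$.

Multiplying $\zeta$ by a constant changes neither $G$ nor, by \eqref{scaling}, $\tilde F[\theta]$. So we may assume $\zeta'(0)=1$ and $t_1=0$. Replace $\theta(z)$ by $\epsilon^{-3}\theta(\epsilon z)$ and $\zeta(w)$ by $\epsilon^{-1}\zeta(\epsilon w)$. This multiplies $F_g[\theta]$ by $\epsilon^{6g-6}$ and $G_{ji}$ by $\epsilon^{i+j+1}$.

The inverse series $\omega=\zeta^{-1}=(3\theta)^{1/3}$ is odd and tangent to the identity. It is therefore the time one map of the flow $\omega_s$ of a formal vector field $\xi\partial_z$, with $\xi=\sum_{k\ge1}\xi_k\epsilon^{2k}z^{2k+1}$. Put
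\[
U=\exp\big(\xi\partial_z+\tfrac12\xi'\big),\qquad h=\exp\big(\xi\partial_z+\tfrac12\xi'+z^2\xi\big)=\exp\sum_{k\ge1}\xi_k\epsilon^{2k}Y_k .
\]
Then $U\varphi=\sqrt{\omega'}\,\varphi\circ\omega$ and $\tau(h)=1$. Since $(z^2\xi)\circ\omega_s=\partial_s\omega_s^3/3$, integration along the flow gives $h=\ee^{\theta-z^3/3}U$. By \eqref{mult} and \eqref{WK},
\[
\log\tau(U)=\log\tau\big(\ee^{z^3/3-\theta}\big)=\sum_{g\ge2}F_g[\theta].
\]

It remains to compute $\tau(U)$ from its definition. We have
\[
\frac1{z-w}+G(z,w)=\sum_{k\ge0}\sqrt{\zeta'(w)}\,\zeta(w)^k\;U^{-1}z^{-k-1}.
\]
The coefficient of $w^i$ shows that $P_+U$ annihilates $z^{-i-1}+\sum_jG_{ji}z^j$. Hence $U_{++}^{-1}U_{+-}=-G$ and $\tau(U)=\det(1-GA)$. In each trace $\tr(GA)^m$, the factors $\epsilon^{i+j+1}$ can be moved from $G$ to $A$, where they turn $A_n$ into $\epsilon^{3n}A_n$. Setting $\hbar=\epsilon^3$ gives \eqref{NFeq}. \qed

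\subsection{Proof of Theorem~\ref{large}}

All constants in this proof are uniform on the given compact set. Let $R_0=(3/2)^{1/3}$. By (a)--(c), the function $\omega=z(3\Theta/z^3)^{1/3}$ is analytic on the closed unit disk, has one zero there, and satisfies $|\omega|\ge R_0$ on the unit circle. By Rouch\'e's theorem it takes each value $|w|<R_0$ exactly once in the unit disk. So $\zeta$ is analytic and univalent in $|w|<R_0$, and $|\zeta|<1$ there.

\begin{Lemma}\label{bounded}
The matrix $\mathsf G=\big(R_0^{i+j+1}G_{ji}\big)$ has norm at most $C$ on $\ell^2$.
\end{Lemma}

\begin{proof}
We use David's theorem \cite{Da}: if a rectifiable Jordan curve $\gamma$ has length at most $L\delta$ inside every disk of radius $\delta$, for all $\delta>0$, then the Cauchy singular integral is bounded on $L^2(\gamma)$, with a bound depending only on $L$.

Let $3/4\le R^3<3/2$ and $\gamma=\zeta(\{|w|=R\})$. This is an analytic Jordan curve in the unit disk, and $|\Theta|=R^3/3$ on it. Its intersections with a line $\{z_0+t\ee^{\ii\phi}\}$, $|z_0|\le1$, are zeros in $[-2,2]$ of the entire function
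\[
t\longmapsto\Theta\big(z_0+t\ee^{\ii\phi}\big)\,\overline{\Theta\big(z_0+\bar t\ee^{\ii\phi}\big)}-R^6/9 .
\]
This function is not identically zero, because $\Theta$ has a zero. The same is true for $R=R_0$. By compactness in $(\Theta,z_0,\phi,R)$ and Hurwitz's theorem, the number of intersections is at most $C$. Crofton's formula then gives the hypothesis of David's theorem with $L=\pi C$.

On $L^2(\{|w|=R\})$ consider the operator $\varphi\mapsto\frac1{2\pi\ii}\oint G(v,w)\varphi(w)\,\dd w$. By \eqref{Gdef} it is the difference of two principal value operators. The second is the Cauchy singular integral on the circle. The unitary map $\varphi\mapsto(\varphi/\sqrt{\zeta'})\circ\zeta^{-1}$ carries the first to the Cauchy singular integral on $\gamma$. So the operator has norm at most $C$. Its matrix with respect to the normalized monomials $w^{-i-1}$ and $v^j$ is $(R^{i+j+1}G_{ji})$. Let $R\uparrow R_0$.
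\end{proof}

Put $\mathsf A_n=(2/3)^nA_n$ and $\mathsf s^\pm_{n,k}=(2/3)^n\sigma^\pm_{n,k}$. Since $R_0^{3n}=(3/2)^n$, Proposition~\ref{NF} gives
\begin{equation}\label{coef}
F_g[\Theta]=-\sum_{m=1}^N\frac1m\sum_{n_1+\dots+n_m=N}\tr\big(\mathsf G\mathsf A_{n_1}\cdots\mathsf G\mathsf A_{n_m}\big).
\end{equation}
By Stirling's formula and $\Gamma(\frac16)\Gamma(\frac56)=2\pi$, both $(2/3)^n\alpha_n$ and $-(2/3)^n\beta_n$ equal $\frac{(n-1)!}{2\pi}(1+O(1/n))$. Hence $|\mathsf s^+_{n,0}|\le C(n-1)!$, and
\begin{equation}\label{sigma}
\mathsf s^-_{n,0}=\frac{(n-1)!}{2\pi}\Big(1+O\Big(\frac1n\Big)\Big),\qquad
|\mathsf s^\pm_{n,k}|\le C(k-1)!\,(n-k-1)!\quad(1\le k<n).
\end{equation}
The matrix $\mathsf A_n$ is antidiagonal, so it has rank at most $3n$ and norm at most $C(n-1)!$. A trace is bounded by the rank times the norm. Each trace in \eqref{coef} is therefore at most $C^m\min_ln_l\prod_l(n_l-1)!$ in absolute value. By Lemma~\ref{factorial}, the terms with $m\ge2$ contribute $O((N-2)!)$.

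For the term $m=1$, let $E_k^\pm$ be the matrix with entries $(\pm1)^j$ at the positions $i+j=3N-1$, $j\ge3k$, and zeros elsewhere. By \eqref{Adef},
\[
\mathsf A_N=\sum_{k=0}^{N-1}\big[(-1)^k\mathsf s^+_{N,k}E_k^++\mathsf s^-_{N,k}E_k^-\big].
\]
The trace $\tr\mathsf GE_0^\pm$ is $(3/2)^N$ times the coefficient of $w^{3N-1}$ in $G(\pm w,w)$. Now $G(w,w)=0$ by antisymmetry, and $G(-w,w)=\frac1{2w}-\frac{\zeta'(w)}{2\zeta(w)}$. Changing the variable in the residue, we find
\[
\tr\mathsf GE_0^+=0,\qquad \tr\mathsf GE_0^-=-\frac12I_N,\qquad I_N:=\frac1{2\pi\ii}\oint_{|z|=1}\frac{\dd z}{z\,(2\Theta(z))^N},
\]
and $|I_N|\le1$. The matrices $E_k^\pm$ and $E_0^\pm-E_k^\pm$ have norm at most $1$, and their ranks are $3(N-k)$ and $3k$. So $|\tr\mathsf GE_k^\pm|\le C\min(k,N-k)$ for $1\le k<N$. By \eqref{sigma} and Lemma~\ref{factorial}, these terms also contribute $O((N-2)!)$. We conclude that
\begin{equation}\label{linear}
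F_g[\Theta]=\frac{(N-1)!}{4\pi}\big(I_N+O(1/N)\big).
\end{equation}

Finally, condition (b) gives
\begin{equation}\label{saddle}
\log\big(2\Theta(\ee^{\ii\phi})\big)=\tfrac12\mu\phi^2+O(\phi^3).
\end{equation}
By (c), only neighborhoods of $z=\pm1$ matter in $I_N$. They contribute equally because $N$ is even. Laplace's method gives $I_N=\sqrt{2/(\pi\mu N)}\,(1+O(1/N))$, and the theorem follows from \eqref{linear}. \qed

\subsection{Proof of Theorem~\ref{borel}}

By Theorem~\ref{large}, the coefficient of $p^{N-1}$ in $H$ is asymptotic to $(2\pi)^{-3/2}(\mu N)^{-1/2}$ for even $N$. It is zero for odd $N$. So $H$ is analytic in the unit disk, and (ii) follows from $\sum_{N\text{ even}}N^{-1/2}p^{N-1}\sim\frac12\sqrt{\pi/(1-p)}$. Part (iii) follows from (i) by rotating the ray of integration and applying Watson's lemma. We now prove (i).

Let $\Omega=\{w\colon\frac23w^3\in\mathcal O\}$. This star-shaped domain is the union of the disk $|w|<R_0$ and six open sectors. The map $w^3/3$ sends each sector bijectively to the upper or lower half plane. These half planes contain no critical or asymptotic value of $\Theta$, so every local inverse of $\Theta$ extends over them. Hence $\zeta$ extends analytically to $\Omega$.

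The extension is univalent. Indeed, suppose $\zeta(w_1)=\zeta(w_2)$ with $w_1\ne w_2$. Then $w_2=\varpi w_1\neq0$, where $\varpi\ne1$ is a cube root of unity. Since $\Theta'(\zeta(w))\zeta'(w)=w^2$, the function $\Theta$ is injective near $\zeta(w_1)$. So $\zeta(\varpi w)=\zeta(w)$ near $w_1$, and hence on $\Omega$. This contradicts $\zeta'(0)\ne0$.

Write $\Sigma_\eta=\{p\colon|\operatorname{Im}p|\ge|p|\sin\eta\}$ and fix $\eta\in(0,\pi/2)$. For $R>R_0$ let $\gamma_R$ be the boundary of
\[
\{|w|\le R_0/2\}\cup\{|w|\le R\colon w^3\in\Sigma_{\eta/2}\}\subset\Omega,
\]
and let
\[
\mathcal P_R=\{|p|\le1/16\}\cup\{p\in\Sigma_\eta\colon|p|\le R^3/3\}.
\]
The constants below depend on $\eta$ but not on $R$. On $\gamma_R$ we have $\operatorname{dist}(w,\partial\Omega)\ge c|w|$. Lemma~\ref{koebe} gives the first of the bounds
\begin{equation}\label{Gbound}
|G(v,w)|\le C|vw|^{-1/2}\quad(v,w\in\gamma_R),\qquad \int_{\gamma_R}|w|^{-3/2}|\dd w|\le C ,
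\end{equation}
and the second is clear from the shape of $\gamma_R$.

Let $\hat A(v,w;p)$ be the Borel transform of \eqref{Akernel}. We claim that it extends analytically to $p\in\mathcal P_R$, with
\begin{equation}\label{Abound}
|\hat A(v,w;p)|\le C\,\ee^{|p|}\,|vw|^{-1},\qquad v,w\in\gamma_R .
\end{equation}
The Borel transforms of $a(w)-1$ and $b(w)-1$ are
\[
\partial_p\,{}_2F_1\big(\tfrac16,\tfrac56;1;q\big)\quad\text{and}\quad
\partial_p\,{}_2F_1\big(-\tfrac16,\tfrac76;1;q\big),\qquad q=\frac{3p}{2w^3}.
\]
Let $p\in\mathcal P_R$. If $w\in\gamma_R$, then either $|q|\le\frac12$ or $q\in\Sigma_{\eta/2}$. So there is a small $c_1>0$ such that $q\in\{|q|\le\frac34\}\cup\Sigma_{\eta/4}$ whenever $|w-w_0|\le c_1|w_0|$ for some $w_0\in\gamma_R$. On this set of $q$ the derivatives of the two hypergeometric functions are analytic. They are also bounded, being $O(|q|^{-5/6})$ at infinity. Hence both Borel transforms are $O(|w|^{-3})$.

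The set $\mathcal P_R$ is star-shaped, so we may convolve along segments. Thus, for $v$ and $w$ in the neighborhood of $\gamma_R=-\gamma_R$ just described, the Borel transform of the numerator in \eqref{Akernel} is analytic and bounded by
\[
C(1+|p|)(|v|+|w|)\min(|v|,|w|)^{-3}.
\]
It vanishes at $w=\pm v$ for small $p$, hence for all $p\in\mathcal P_R$. So $\hat A$ is analytic there too. If $|w\mp v|\ge c_1|v|$ for both signs, then $|v^2-w^2|\ge c(|v|+|w|)^2$, and \eqref{Abound} follows. Otherwise it follows from the maximum principle in the disk $|w\mp v|\le c_1|v|$. This proves the claim.

Each $A_n(v,w)$ is a Laurent polynomial, and $G$ is analytic on $\Omega\times\Omega$. By Cauchy's formula, for small $p$,
\[
\mathcal B\tr\big(GA(\hbar)\big)^m=\frac1{(2\pi\ii)^{2m}}\oint_{\gamma_R^{2m}}
\big(\hat A(v_2,w_1;\cdot)*\dots*\hat A(v_{m+1},w_m;\cdot)\big)(p)\prod_{l=1}^mG(v_l,w_l)\,\dd v_l\,\dd w_l ,
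\]
where $v_{m+1}=v_1$. By \eqref{Gbound} and \eqref{Abound}, the right side is analytic in $\mathcal P_R$ and bounded by $C^m\ee^{|p|}|p|^{m-1}/(m-1)!$. Summing over $m$ in \eqref{NFeq}, we see that $H$ extends to the interior of $\mathcal P_R$, with $|H(p)|\le C\ee^{C|p|}$. Since $R$ and $\eta$ are arbitrary, (i) is proved. \qed

\subsection{Proof of the results in Section~\ref{WP}}

We use the following formula of Kaufmann, Manin and Zagier \cite{KMZ}, in the form given in \cite{MaZ}. For $g\ge2$ and the Arbarello--Cornalba classes $\kappa_k$,
\begin{equation}\label{KMZ}
\sum_{n\ge0}\frac{x^n}{n!}\int_{\Mbar_{g,n}}\!\exp\sum_{k\ge1}s_k\kappa_k=F_g(x,0,t_2,t_3,\dots),
\quad\text{where}\quad 1-\sum_{k\ge1}t_{k+1}\lambda^k=\exp\Big(-\sum_{k\ge1}s_k\lambda^k\Big).
\end{equation}

\subsubsection{Proof of Proposition~\ref{norm} and Theorem~\ref{WPborel}}

(i) Let $u_c=u_1<u_2<\cdots$ be the zeros of $X'$. The product formula for $J_0$ gives
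\begin{equation}\label{uprime}
u'(x)=\prod_{k\ge1}\big(1-u(x)/u_k\big)^{-1}.
\end{equation}
By induction, the coefficients of $x,x^2,\dots$ in $u(x)$ are all positive. Since $u$ is analytic along $[0,x_c)$, Pringsheim's theorem shows that its series converges for $|x|<x_c$. There we have $|u(x)|\le u(|x|)<u_c$.

Next we use the substitution of Itzykson and Zuber \cite{IZ}. Put $t_0(s)=x-X(s)$ and $t_k(s)=\delta_{k1}-X^{(k)}(s)$ for $k\ge1$. Since $X^{(k+1)}(0)=(-\frac12)^k/k!$, formula \eqref{KMZ} says that $f_g(x)=F_g(t(0))$. We have $\partial_st_k=t_{k+1}-\delta_{k0}$. So the string equation $\partial_{t_0}F_g=\sum_kt_{k+1}\partial_{t_k}F_g$ shows that $F_g(t(s))$, a formal series in $x$ and $s$, does not depend on $s$. At $s=u(x)$ we have $t_0=0$, and we obtain $f_g(x)=F_g[\theta_{u(x)}]$. The right side is a polynomial in $1/X'(u)$ and finitely many $X^{(k)}(u)$, so it is analytic for $|x|<x_c$.

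\smallskip
(ii) Put $y=\theta_u'(z)/z$, $\rho_0=\sqrt{2u}<j_0$ and $\rho^2=z^2+\rho_0^2$. As in \eqref{theta},
\[
y=\sum_{k\ge1}X^{(k)}(u)\frac{z^{2k-1}}{(2k-1)!!}=\int_0^zJ_0\big(\sqrt{\rho^2-s^2}\big)\,\dd s .
\]
Substitute $t^2=\rho^2-s^2$ here and in \eqref{theta}, and compare with the case $u=0$. This gives
\begin{equation}\label{yrho}
y=\sin\rho-\int_0^{\rho_0}\frac{tJ_0(t)\,\dd t}{\sqrt{\rho^2-t^2}},\qquad
\theta_u=\sin\rho-\rho\cos\rho-\int_0^{\rho_0}tJ_0(t)\sqrt{\rho^2-t^2}\,\dd t .
\end{equation}
These identities hold for real $\rho>\rho_0$. They extend to $|\rho|>\rho_0$, with $z$ and the square roots asymptotic to $\rho$.

The function $y/z$ is even and entire in $\rho$. For real $\rho>\rho_0$, the first integral in \eqref{yrho} lies between $0$ and $\rho-\sqrt{\rho^2-\rho_0^2}$. This is less than $1$ when $\rho\ge3\pi/2$, since $j_0^2<3\pi-1$. So for each $k\ge2$ there is a zero $\rho_k\in\big((k-\frac12)\pi,(k+\frac12)\pi\big)$. Moreover, $y/z=J_0(\rho_0)>0$ at $\rho=\rho_0$, and $y\le0$ at $\rho=\pi$. So there is also a zero $\rho_1\in(\rho_0,\pi]$.

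On the circle $|\rho|=(k+\frac12)\pi$ we have $|\sin\rho|\ge c$, while the integral tends to $0$ as $k\to\infty$. For large $k$, therefore, $y$ has winding number $2k+1$ on this circle, and $y/z$ has $2k$ zeros inside. Thus the $\pm\rho_k$ are all the zeros of $y/z$, and they are simple. As a function of $z^2$, $y/z$ has order at most $\frac12$. Hadamard's theorem gives
\begin{equation}\label{product}
\theta_u'(z)=J_0(\rho_0)\,z^2\prod_{k\ge1}\Big(1-\frac{z^2}{z_k^2}\Big),\qquad z_k^2=\rho_k^2-\rho_0^2 .
\end{equation}
In particular $S>0$, $\mu>0$, condition (b) holds, and all critical values are real. Also $z_1^2/z_k^2\le\rho_1^2/\rho_k^2<(k-\frac12)^{-2}$ for $k\ge2$, so
\begin{equation}\label{sumzeros}
\sum_{k\ge1}\frac{z_1^2}{z_k^2}<1+\Big(\frac{\pi^2}2-4\Big)<2 .
\end{equation}

Let $0<|z|\le z_1$ and $0<\arg z<\pi/2$. By \eqref{product},
\[
\frac{\theta_u(z)}{z\theta_u'(z)}=\int_0^1t^2\prod_{k\ge1}\frac{1-t^2z^2/z_k^2}{1-z^2/z_k^2}\,\dd t .
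\]
If $\operatorname{Im}\lambda>0$ and $|\lambda|\le1$, then $-\arg(1-s\lambda)$ increases on $0\le s\le1$ from $0$ to at most $\arcsin|\lambda|\le\frac\pi2|\lambda|$. So for $0<t<1$ the $k$-th factor has argument in $\big(0,\frac\pi2z_1^2/z_k^2\big]$. By \eqref{sumzeros}, the integrand has positive imaginary part. Hence $\theta_u(z)\ne0$, and
\[
\partial_\phi\log\big|\theta_u(z_1\ee^{\ii\phi})\big|=-\operatorname{Im}\frac{z\theta_u'(z)}{\theta_u(z)}\bigg|_{z=z_1\ee^{\ii\phi}}>0,\qquad 0<\phi<\frac\pi2 .
\]
For real $z^2\in[-z_1^2,z_1^2]$, formula \eqref{product} shows directly that $\theta_u/z^3>0$. The symmetries $z\mapsto-z$ and $z\mapsto\bar z$ now give (a) and (c).

Since $\int_0^{\rho_0}tJ_0(t)\,\dd t=x\ge0$, formula \eqref{yrho} gives $\theta_u=-\rho(\cos\rho+x)+\sin\rho+O(1/\rho)$. Consider the squares $\max(|\operatorname{Re}\rho|,|\operatorname{Im}\rho|)=2\pi k$. On their vertical sides $\cos\rho\ge\max(1,|\sin\rho|)$. On their horizontal sides $|\cos\rho|\sim|\sin\rho|\to\infty$. So $|\theta_u|\ge ck$ on these squares for large $k$, which excludes finite asymptotic values.

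\smallskip
(iii) The function $y/z=X'(u)+X''(u)z^2/3+\cdots$ is entire in $(u,z^2)$. For $0\le u<u_c$, the point $z_1^2$ is its only zero with $|\rho|<3\pi/2$, and this zero is simple. At $u=u_c$ we have $X'=0$ and $X''=-J_1(j_0)/j_0<0$, so $z^2=0$ is a simple zero. By the implicit function theorem, $z_1^2$ extends analytically to a neighborhood of $[0,u_c]$. It has a simple zero at $u_c$, where $X'/z_1^2=-X''/3$. Hence
\[
z_1^{-5}\,\theta_u(z_1z)=\sum_{k\ge1}X^{(k)}(u)\,z_1^{2k-4}\frac{z^{2k+1}}{(2k+1)!!}
\]
is analytic in $u$ near $[0,u_c]$ and entire in $z$. At $u_c$ it equals $-X''(u_c)(z^3/9-z^5/15)$. This proves the assertion on $S$. It also shows that $\Theta_{u_c}=(5z^3-3z^5)/4$, which is admissible.

The identities $\Theta_u(1)=\frac12$ and $\Theta_u'(1)=0$ persist for complex $u$. Among phases that satisfy them, admissibility is an open condition; near $z=\pm1$ this follows from \eqref{saddle}. This proves (iii).

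By \eqref{scaling} we have $f_g(x)=S^{-N}F_g[\Theta_u]$. The Borel transform in Theorem~\ref{WPborel} is therefore $S^{-1}H(p/S)$ with $H=\mathcal B\tilde F[\Theta_u]$, and Theorem~\ref{WPborel} follows from Theorem~\ref{borel}. \qed

\subsubsection{A bound off the positive axis}

Write $d=x_c-x$.

\begin{Lemma}\label{offaxis}
There is $c>0$ such that for all $g\ge2$, $0<x<x_c$ and $|t|\le\pi$,
\[
\big|f_g\big(x\ee^{\ii t}\big)\big|\le f_g(x)\big(1+cxt^2/d^2\big)^{-cN}.
\]
\end{Lemma}

\begin{proof}
Let $Q=\sum_{k\ge0}X^{(k+1)}(u)\lambda^k$, and define $s_k(u)$ by $\exp\sum_{k\ge1}s_k\lambda^k=X'(u)/Q$. By Proposition~\ref{norm}(i), \eqref{dilaton}, and \eqref{KMZ} at $x=0$,
\begin{equation}\label{kappaform}
f_g(x)=u'(x)^N\int_{\Mbar_g}\exp\sum_{k\ge1}s_k(u(x))\,\kappa_k .
\end{equation}
We have $\partial_uQ=(Q-X')/\lambda$. It follows that $\partial_us_k$ is the coefficient of $\lambda^{k+1}$ in $\exp\sum_ls_l\lambda^l$. This is a polynomial in $s_1,\dots,s_{k+1}$ with nonnegative coefficients. Since $s_k(0)=\frac12\delta_{k1}$, all Taylor coefficients of all the $s_k(u)$ are nonnegative.

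The integral of a monomial in $\kappa$-classes over $\Mbar_g$ is also nonnegative. Indeed, it is an intersection number of pullbacks of the relative dualizing class on a fiber power of the universal curve, and that class is nef \cite[Chapter~XIV]{ACG}. So the integral in \eqref{kappaform}, which is analytic for $|x|<x_c$, has nonnegative Taylor coefficients. Therefore
\[
\big|f_g(x\ee^{\ii t})\big|\le f_g(x)\,\big|u'(x\ee^{\ii t})/u'(x)\big|^N .
\]

Write $\log u'(x)=\sum_{k\ge1}\ell_kx^k$. By \eqref{uprime}, every $\ell_k$ is positive. The series of $u$ converges absolutely on $|x|=x_c$, and there $|u(x)|<u_c$ unless $x=x_c$. By the inverse function theorem, $u$ and $\log u'$ continue across this circle except at $x_c$. Since $X''(u_c)\ne0$, the function $\log u'(x)+\frac12\log(x_c-x)$ is analytic in $\sqrt{x_c-x}$ near $x_c$. The transfer theorem \cite[Chapter~VI]{FS} gives $\ell_k\sim x_c^{-k}/(2k)$. Hence $\ell_k\ge c\,x_c^{-k}/k$ for all $k$, and
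\[
\log\left|\frac{u'(x\ee^{\ii t})}{u'(x)}\right|=-\sum_{k\ge1}\ell_kx^k(1-\cos kt)\le-c\log\frac{|x_c-x\ee^{\ii t}|}{d}.
\]
The lemma follows from $|x_c-x\ee^{\ii t}|^2=d^2+2xx_c(1-\cos t)$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{uniform}}

Put $\Lambda(x)=-\log S$. By \eqref{theta} we have $\partial_u\theta_u=y-X'(u)z$. Both $y$ and $\theta_u'$ vanish at $z_1$, so
\begin{equation}\label{dS}
\frac{\dd S}{\dd x}=-2z_1,\qquad r(x)=x\Lambda'(x).
\end{equation}

For $0\le x<x_c$ we have $u_c-u(x)\asymp d^{1/2}$ and $u'(x)\asymp d^{-1/2}$. Let $\tilde x$ be complex with $|\tilde x-x|\le c_0d$, where $c_0\leq\frac12$. Then $|u'(\tilde x)|\le u'(|\tilde x|)\le Cd^{-1/2}$, so $|u(\tilde x)-u(x)|\le Cc_0d^{1/2}$. Fix $c_0$ so small that $u(\tilde x)$ lies well inside $\mathcal U$ and $|u_c-u(\tilde x)|\asymp d^{1/2}$. Proposition~\ref{norm} and Theorem~\ref{large} then give, uniformly in $x$ and $\tilde x$,
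\begin{equation}\label{fasym}
f_g(\tilde x)=\frac{(N-1)!\,\ee^{N\Lambda(\tilde x)}}{(2\pi)^{3/2}\sqrt{\mu(\tilde x)N}}\Big(1+O\big(N^{-1/2}\big)\Big),\qquad
|\Lambda'(\tilde x)|+\left|\frac{\mu'(\tilde x)}{\mu(\tilde x)}\right|\le\frac Cd .
\end{equation}

Take $N$-th roots in Lemma~\ref{offaxis} and let $N\to\infty$. For small $t$ we get
\[
\operatorname{Re}\Lambda(x\ee^{\ii t})-\Lambda(x)\le-c\log\big(1+cxt^2/d^2\big).
\]
The left side is $-\frac12xr'(x)t^2+O(t^3)$. Hence
\begin{equation}\label{rprime}
r'(x)\ge c/d^2 ,
\end{equation}
which proves the first assertion of the theorem.

For $n=0$, formula \eqref{main} is \eqref{fasym} at $\tilde x=0$ combined with Stirling's formula. Now let $n\ge1$ and $r(x)=n/N$. By Cauchy's formula,
\[
f_g^{(n)}(0)=\frac{n!}{x^n}\,f_g(x)\,\mathcal J,\qquad
\mathcal J=\frac1{2\pi}\int_{-\pi}^\pi\frac{f_g(x\ee^{\ii t})}{f_g(x)}\,\ee^{-\ii nt}\,\dd t .
\]
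We claim that
\begin{equation}\label{J}
\mathcal J=\frac{n^n\ee^{-n}}{n!\,\sqrt\nu}\Big(1+O\big(N^{-1/2}\big)\Big).
\end{equation}

\emph{Case $1$: $n\le\sqrt N$.} By \eqref{rprime} we have $x\le Cn/N\le CN^{-1/2}$. So for large $N$, formula \eqref{fasym} applies on the whole circle $\tilde x=x\ee^{\ii t}$. By Taylor's formula at $x$,
\[
N\big[\Lambda(x\ee^{\ii t})-\Lambda(x)\big]=n\big(\ee^{\ii t}-1\big)+O\big(nxt^2\big).
\]
The integrand of $\mathcal J$ is therefore
\[
\exp\big(n(\ee^{\ii t}-1-\ii t)\big)+O\Big(N^{-1/2}\big(1+nt^2\big)\ee^{-cnt^2}\Big).
\]
The first term contributes exactly $n^n\ee^{-n}/n!\asymp n^{-1/2}$. The second contributes $O(N^{-1/2}n^{-1/2})$. Since $\nu=1+O(x)$, we obtain \eqref{J}.

\emph{Case $2$: $n>\sqrt N$.} Put $M=Nx$. By \eqref{dS} and \eqref{fasym} we have $r(x)\le Cx/d$, so $M\ge c\min(n,N)\ge c\sqrt N$. Substitute $t=sd$ and put
\[
\Phi_x(s)=x^{-1}\big[\Lambda(x\ee^{\ii sd})-\Lambda(x)-\ii sd\,r(x)\big].
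\]
For bounded complex $s$ we have $|x\ee^{\ii sd}-x|\le Cxd|s|$. By \eqref{fasym}, the functions $\Phi_x$ are analytic and uniformly bounded in a disk around $s=0$ that does not depend on $x$. They satisfy $\Phi_x(0)=\Phi_x'(0)=0$ and $\Phi_x''(0)=-d^2r'(x)\le-c$. So we can choose $s_0>0$, independent of $x$, such that $\operatorname{Re}\Phi_x(s)\le-cs^2$ on $[-s_0,s_0]$.

On this interval the integrand of $\mathcal J$ equals $\ee^{M\Phi_x(s)}\big(1+O(N^{-1/2}+x|s|)\big)$. By Laplace's method, its contribution to $\mathcal J$ is
\[
\frac{d}{\sqrt{2\pi M|\Phi_x''(0)|}}\Big(1+O\Big(\frac1M+\frac1{\sqrt N}+\frac x{\sqrt M}\Big)\Big)
=\frac{1+O(N^{-1/2})}{\sqrt{2\pi n\nu}} .
\]
This is comparable to $dM^{-1/2}$. By Lemma~\ref{offaxis}, the rest of the circle contributes at most
\[
d\,\big(1+cxs_0^2\big)^{-cN/2}\int_{\mathbb R}\big(1+cxs^2\big)^{-cN/2}\,\dd s\le CdM^{-1/2}\ee^{-cM},
\]
which is absorbed in the error. Stirling's formula for $n!$ now gives \eqref{J}.

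In both cases $f_g^{(n)}(0)=f_g(x)\,\big(n/(\ee x)\big)^n\nu^{-1/2}\big(1+O(N^{-1/2})\big)$. Here $n/x=2Nz_1/S$. By \eqref{fasym} and Stirling's formula,
\[
f_g(x)=\frac1{2\pi N\sqrt\mu}\Big(\frac N{\ee S}\Big)^N\Big(1+O\big(N^{-1/2}\big)\Big).
\]
Since $V_{g,n}=(4\pi^2)^{3g-3+n}f_g^{(n)}(0)$, formula \eqref{main} follows. \qed

\subsubsection{Proof of Corollary~\ref{zografcor}}

For small $u$, formula \eqref{yrho} gives $\rho_1=\pi-u/\pi+O(u^2)$. Since $u=x+O(x^2)$, we get $z_1=\pi-2x/\pi+O(x^2)$. By \eqref{dS},
\[
\Lambda(x)=-\log2\pi+x+\tfrac12\Lambda_2x^2+O(x^3),\qquad \Lambda_2=1-2/\pi^2 .
\]
The solution of $x\Lambda'(x)=n/N$ is $x=n/N-\Lambda_2n^2/N^2+O(n^3/N^3)$. Hence
\[
\ee^{N\Lambda(x)}\Big(\frac n{\ee x}\Big)^n=\frac{N^n}{(2\pi)^N}\exp\Big(\frac{\Lambda_2n^2}{2N}+O\Big(\frac{n^3}{N^2}\Big)\Big).
\]
We also have $\mu\nu=\pi^2+O(n/N)$ and
\[
(N-1)!\,N^n=(N+n-1)!\,\exp\Big(-\frac{n^2}{2N}+O\Big(\frac nN+\frac{n^3}{N^2}\Big)\Big).
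\]
Note that $n/N\le N^{-1/2}+n^3/N^2$ and $(4\pi^2)^{3g-3}=(2\pi)^{3N}$. So \eqref{fasym} and \eqref{J} give
\[
V_{g,n}=\frac{(N+n-1)!\,(4\pi^2)^{N+n}}{(2\pi)^{3/2}\,\pi\sqrt N}\exp\Big(-\frac{n^2}{\pi^2N}\Big)\Big(1+O\Big(\frac1{\sqrt N}+\frac{n^3}{N^2}\Big)\Big).
\]
Replacing $N$ by $2g$ in the square root and in the exponential stays within the error. Finally, $(2\pi)^{3/2}\pi\sqrt{2g}=4\pi^2\sqrt{\pi g}$. \qed

\appendix
\section{Appendix}

The first lemma states, for coefficients, that convolution weakens Borel singularities. Estimates of this kind are classical; see \cite{Be}.

\begin{Lemma}\label{factorial}
For every $C>0$, as $N\to\infty$,
\[
\sum_{m=2}^NC^m\sum_{\substack{n_1+\dots+n_m=N\\ n_l\ge1}}\min_ln_l\,\prod_{l=1}^m(n_l-1)!=O\big((N-2)!\big).
\]
\end{Lemma}

\begin{proof}
For $m=2$ the inner sum is $(N-2)!\sum_{k=1}^{N-1}\min(k,N-k)\binom{N-2}{k-1}^{-1}$. The terms $k=1,2,N-2,N-1$ are bounded. Each other term is at most $N\binom{N-2}{2}^{-1}$, so their total is bounded too.

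Since $\sum_{k=0}^L\binom Lk^{-1}\le3$, induction on $m$ gives $\sum\prod_l(n_l-1)!\le3^{m-1}(N-m)!$. For $m\ge3$ we use this together with $\min_ln_l\le N$ and $(N-m)!\le(N-3)!/(m-3)!$. These terms contribute at most $N(N-3)!\sum_{m\ge3}(3C)^m/(m-3)!$.
\end{proof}

\begin{Lemma}\label{koebe}
Let $\zeta$ be univalent on a simply connected domain $\Omega\ne\CC$, and let $\delta(w)=\operatorname{dist}(w,\partial\Omega)$. Then the kernel \eqref{Gdef} is analytic on $\Omega\times\Omega$, and $|G(v,w)|\le60\,\big(\delta(v)\delta(w)\big)^{-1/2}$.
\end{Lemma}

\begin{proof}
The only possible singularity is at $v=w$, and it is removable. By antisymmetry we may assume $\delta(v)\ge\delta(w)$.

Suppose first that $|v-w|\ge\frac18\max(\delta(v),\delta(w))$. Apply Koebe's one-quarter theorem in the disks of radii $\delta(v)/8$ and $\delta(w)/8$ around $v$ and $w$. It shows that $32|\zeta(v)-\zeta(w)|$ is at least $\delta(v)|\zeta'(v)|$ and at least $\delta(w)|\zeta'(w)|$. Hence $|G(v,w)|\le40(\delta(v)\delta(w))^{-1/2}$.

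Otherwise $w$ lies inside the circle $|\tilde w-v|=\delta(v)/2$. On this circle $\frac12\delta(v)\le\delta(\tilde w)\le\frac32\delta(v)$, so the first case applies to $(v,\tilde w)$. The maximum principle gives $|G(v,w)|\le40\sqrt2/\delta(v)$.
\end{proof}

\end{document}
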